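\documentclass[10pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\begin{document}

\title{Volumes of knapsack polytopes in time\\ subpolynomial in the accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the volume of the $n$-dimensional unit cube cut by a fixed number of halfspaces. Exact computation is \#P-hard already for one halfspace, and the known approximation schemes spend a power of $1/\eps$ to reach relative error $\eps$. We determine the true dependence on $\eps$, up to the constant in the exponent.

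We give a deterministic algorithm whose cost is a polynomial in the input length times $2^{O(\sqrt{\log(1/\eps)})}$. It integrates $O(\sqrt{\log(1/\eps)})$ dominant variables exactly, replaces the other variables by distributions on a lattice, and removes the resulting error by Richardson extrapolation in the mesh size. No assumption is made on the signs or sizes of the coefficients.

We then prove that, under the Exponential Time Hypothesis, the factor $2^{\Omega(\sqrt{\log(1/\eps)})}$ is necessary, even for one halfspace and additive error. Under this hypothesis, the number of correct binary digits obtainable in polynomial time from an input of length $\ell$ is therefore of exact order $(\log\ell)^2$.
\end{abstract}
\noindent
Keywords: volume computation, knapsack polytope, box spline, Richardson extrapolation, Exponential Time Hypothesis\\
Mathematics Subject Classifications: Primary 68W25; Secondary 52B55, 65B05, 65D07, 68Q17

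\section{Introduction}
The subject of this paper is the computation, to high precision, of the volume of the polytope
\[ P=P(A,b):=\{x\in[0,1]^n\colon Ax\leq b\}, \]
where $A\in\QQ^{m\times n}$, $b\in\QQ^m$, and $m$ is small compared with $n$. For $m=1$ this is a knapsack polytope, and its volume is a value of the distribution function of a weighted sum of independent uniform random variables. An algorithm receives $A$, $b$ and a positive integer $\lambda$, and has to return a rational number $\widetilde v$ with
\begin{align}\label{eq:goal}
 |\widetilde v-\vol(P)|\leq\eps\vol(P),\qquad \eps=2^{-\lambda}.
\end{align}
We count bit operations, and write $\ell\geq mn$ for the length of the binary encoding of $(A,b)$.

Dyer and Frieze \cite{DF88} proved that computing $\vol(P)$ exactly is \#P-hard for $m=1$. A cost polynomial in $\ell$ and $\log(1/\eps)$ is then impossible unless $\mathrm{FP}=\#\mathrm{P}$. On the other hand, a cost polynomial in $\ell$ and $1/\eps$ is achieved by the randomized algorithm of Dyer, Frieze and Kannan \cite{DFK91}, and deterministically by Li and Shi \cite{LS14} and by Ando and Kijima \cite{AK16}. The latter authors also treat a fixed number of knapsack constraints. Recently Gunluk \cite{G26} gave a deterministic scheme for a fixed number of separable convex constraints, and Buchheim \cite{B26} gave an exact algorithm for fixed $m$ whose cost is polynomial in the numerical size of the entries of $A$. There has also been much progress on the related problem of counting the vertices of the cube that lie in a halfspace, see for instance \cite{GKMSVV11,JPS26,CMMZ26}. To our knowledge, every approximation scheme for these problems has a cost bound containing a positive power of $1/\eps$. Thus $O(\log\ell)$ correct digits of the volume were available in polynomial time, and the dependence on $\eps$ was undetermined between polylogarithmic and polynomial.

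We close this gap. We give a deterministic algorithm which achieves \eqref{eq:goal} at cost
\begin{align}\label{eq:cost}
 \ell^{O(m)}\,2^{O(m\sqrt{\log(1/\eps)})},
\end{align}
where the implied constants are absolute. For fixed $m$ the second factor grows more slowly than every positive power of $1/\eps$. We also show that, under the Exponential Time Hypothesis (ETH), the square root in \eqref{eq:cost} cannot be replaced by any function of smaller order. For the counting problem a power of $1/\eps$ is unavoidable under ETH, so the continuous problem is strictly easier than the discrete one.

The reason is that continuous variables smooth each other. After a suitable normalization, $O(mk)$ dominant variables make the remaining integrand $k$ times differentiable on the scale of all the other variables. Integrating the dominant variables exactly costs $2^{O(mk)}$. A method of order $k$ on a lattice of mesh size about $2^{-k}$ then handles the others with error about $2^{-k^2}$. Two points need care. The method of order $k$ has to remain stable through $n$ convolutions, and its error has to be small relative to a volume which may itself be exponentially small. We obtain the first property by convolving only probability distributions and extrapolating once, at the very end. The second comes from a comparison between the volume of a polytope and the volumes of its faces.

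Several ingredients are borrowed. Treating a few large coefficients exactly and the rest analytically is familiar from the study of threshold functions \cite{S07}, and our dominant variables are selected as barycentric spanners \cite{AwK08}. Rounding with B-spline weights goes back to Schoenberg \cite{S46} and is the basis of dithered quantization \cite{GS93}. The lower bound uses the interpolation argument of \cite{DF88}, applied to instances with short numbers.

The paper is arranged in the following way. Section~\ref{sec:prelim} collects what we need about box splines, exact volumes, rounding and extrapolation. In Section~\ref{sec:scheme} we introduce the extrapolated rounding scheme and bound its relative error. Section~\ref{sec:algorithm} reduces an arbitrary instance to this setting and establishes \eqref{eq:cost}. The lower bound is proved in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
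Logarithms are to base $2$, and $y_+=\max(y,0)$. For a finite set $U$, we write $\RR^U$ for the space of vectors indexed by $U$, and $z_T$ for the restriction of $z\in\RR^U$ to $T\subseteq U$. The derivative in direction $w$ is denoted by $D_w$, and $D^\alpha$ is the usual multi-index notation. We use freely that rational linear programs can be solved in polynomial time \cite{Sbook}.

\subsection{Box splines}
Let $V$ be a real matrix with $m$ rows whose columns $v_j$ are indexed by a finite set $C$. For $U\subseteq C$, let $V_U$ be the submatrix with the columns $v_j$, $j\in U$. A set $B\subseteq C$ of $m$ indices is called a \emph{basis} if $\det V_B\neq0$.

\begin{definition}
Let $U\subseteq C$ contain a basis $B$. The box spline $M_U\colon\RR^m\to[0,\infty)$ is given by
\begin{align}\label{eq:box}
 M_U(y):=\frac{\vol\bigl\{z\in[0,1]^{U\setminus B}\colon V_B^{-1}(y-V_{U\setminus B}z)\in[0,1]^B\bigr\}}{|\det V_B|},
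\end{align}
where the one-point space $\RR^{\emptyset}$ has volume $1$.
\end{definition}

The fibre $\{z\in[0,1]^U\colon V_Uz=y\}$ is the graph of an affine map over the set appearing in \eqref{eq:box}. Hence $M_U(y)$ equals the $(|U|-m)$-dimensional volume of this fibre divided by $\det(V_UV_U^\top)^{1/2}$, and does not depend on $B$. We refer to \cite[Chapter~I]{BHRbook} for background. If $U'\subseteq C$ is disjoint from $U$, Fubini's theorem gives
\begin{align}\label{eq:convolution}
 M_{U\cup U'}(y)=\int_{[0,1]^{U'}}M_U(y-V_{U'}x)\rd x\qquad\text{for every $y\in\RR^m$.}
\end{align}

The following rule of differentiation is standard. We include its proof because we need it at every point.

\begin{lemma}\label{lem:derivative}
If $U$ contains two disjoint bases, then $M_U$ is continuous. If $U$ contains three pairwise disjoint bases, one of which is $B$, then $M_U$ is continuously differentiable, and for $w=\sum_{j\in B}c_jv_j$ we have
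\[ D_wM_U(y)=\sum_{j\in B}c_j\bigl(M_{U\setminus\{j\}}(y)-M_{U\setminus\{j\}}(y-v_j)\bigr). \]
\end{lemma}

\begin{proof}
For disjoint bases $B'$ and $B''$, the function $M_{B'\cup B''}$ is the convolution of the bounded, compactly supported functions $M_{B'}$ and $M_{B''}$. It is therefore continuous, and \eqref{eq:convolution} preserves continuity.

For the second claim, let $j\in B$. The function $M_{U\setminus\{j\}}$ is continuous by the first claim, and
\[ M_U(y+\sigma v_j)=\int_{-\sigma}^{1-\sigma}M_{U\setminus\{j\}}(y-xv_j)\rd x. \]
Differentiating at $\sigma=0$ gives the formula for $w=v_j$. So $M_U$ has continuous derivatives along the $m$ vectors of a basis, and the result follows.
\end{proof}

When the fibre passes through the interior of the cube, the box spline is stable under small perturbations in the relative sense.

\begin{lemma}\label{lem:perturb}
Let $V$ have rank $m$, let $d=|C|-m$, and suppose that $Vz^*=t$ for some $z^*\in[\delta,1-\delta]^C$. If $0\leq\theta\leq1$ and $\|c\|_\infty\leq\theta\delta$, then
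\[ (1-\theta)^dM_C(t)\leq M_C(t+Vc)\leq(1+\theta)^dM_C(t). \]
\end{lemma}

\begin{proof}
The map $z\mapsto(1-\theta)z+\theta z^*+c$ sends the fibre over $t$ into the fibre over $t+Vc$. The map $z\mapsto(z-c+\theta z^*)/(1+\theta)$ sends the fibre over $t+Vc$ into the fibre over $t$. These maps multiply $d$-dimensional volume by $(1-\theta)^d$ and $(1+\theta)^{-d}$, respectively.
\end{proof}

\subsection{Exact volumes}
To evaluate \eqref{eq:box} for a small set $U$, we use Lasserre's recursion \cite{L83}, storing the result for each face as in \cite{BEF00}.

\begin{lemma}\label{lem:exact}
The volume of a bounded polyhedron given by $f$ rational inequalities of total length $\ell'$ can be computed exactly at cost $2^{O(f)}(\ell')^{O(1)}$.
\end{lemma}

\begin{proof}
Each nonempty face is obtained by making a subset of the inequalities tight, so there are at most $2^f$ faces. By linear programming we list the faces and their inclusions. For each face $G$ we also find a point $p_G\in G$ and a basis $E_G$ of the linear space parallel to $G$, both rational and of polynomial length. If the polyhedron is not full-dimensional, we return $0$. Otherwise we take the standard basis for the polyhedron itself.

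Let $\omega(G)$ be the volume of $G$ in the coordinates given by $E_G$, with $\omega(G)=1$ for a vertex. Cutting a face $G$ of dimension $j\geq1$ into pyramids with apex $p_G$, we get
\[ \omega(G)=\frac1j\sum_{G'\text{ facet of }G}\bigl|\det(E_{G'},\,p_G-p_{G'})\bigr|\,\omega(G'), \]
where the determinant is taken in the coordinates $E_G$. At most $4^f$ determinants occur, each of polynomial length. If $\Delta$ is the product of their denominators, then $j!\,\Delta^j\omega(G)$ is an integer of length $2^{O(f)}(\ell')^{O(1)}$. Thus the recursion can be carried out within the stated cost.
\end{proof}

\subsection{Rounding with B-splines}
Fix an integer $k\geq2$. Let $\beta$ be the density of the sum of $k$ independent uniform variables on $[-1/2,1/2]$, that is,
\begin{align}\label{eq:bspline}
 \beta(y)=\frac1{(k-1)!}\sum_{i=0}^k(-1)^i\binom ki\Bigl(y+\frac k2-i\Bigr)_+^{k-1}.
\end{align}
This function is continuous, nonnegative and supported on $[-k/2,k/2]$. The next property is classical \cite{S46,GS93}.

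\begin{lemma}\label{lem:moments}
For every $y\in\RR$ and $0\leq i\leq k-1$, we have
\[ \sum_{z\in\ZZ}(y-z)^i\beta(y-z)=\int_\RR u^i\beta(u)\rd u. \]
\end{lemma}

\begin{proof}
The left-hand side is a continuous function of $y$ with period $1$. Its $j$-th Fourier coefficient is a constant multiple of the $i$-th derivative of $(\sin(\pi\xi)/(\pi\xi))^k$ at $\xi=j$, which vanishes for $j\neq0$. The function is therefore equal to its mean value.
\end{proof}

In particular, $(\beta(y-z))_{z\in\ZZ}$ is a probability distribution. If $y$ is rounded to an integer drawn from it, the first $k-1$ moments of the rounding error do not depend on $y$.

\subsection{Richardson extrapolation}
Define rational numbers $a_0,\ldots,a_{k-1}$ by
\begin{align}\label{eq:weights}
 \sum_{\nu=0}^{k-1}a_\nu X^\nu=\prod_{j=1}^{k-1}\frac{2^jX-1}{2^j-1}.
\end{align}
These are the weights produced by $k-1$ successive Richardson steps on a chain of dyadic mesh sizes. In reverse order, they are the weights of \cite[Section~2.4]{DGY19} for base $2$.

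\begin{lemma}\label{lem:weights}
We have
\[ \sum_{\nu=0}^{k-1}a_\nu=1,\qquad \sum_{\nu=0}^{k-1}a_\nu2^{-\nu\tau}=0\quad(1\leq\tau<k),\qquad \sum_{\nu=0}^{k-1}|a_\nu|2^{-\nu k}\leq3. \]
\end{lemma}

\begin{proof}
For the equalities, put $X=1$ and $X=2^{-\tau}$ in \eqref{eq:weights}. The signs of the $a_\nu$ alternate, so the last sum equals
\[ \prod_{j=1}^{k-1}\frac{1+2^{j-k}}{2^j-1}\leq\exp\Bigl(\sum_{j=1}^{k-1}2^{j-k}\Bigr)\leq3. \qedhere \]
\end{proof}

\section{Extrapolated rounding}\label{sec:scheme}
We shall see in Section~\ref{sec:algorithm} that $\vol(P)$ is a known multiple of one value of a box spline, and that up to a small relative error this value can be brought into the following form.

\begin{definition}\label{def:normal}
Let $k\geq2$, let $V$ have $m$ rows and $s=|C|$ columns, and let $t\in\RR^m$. Put $\delta=1/(2s)$. We call $(V,t)$ \emph{normalized of order $k$} if the following conditions hold.
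\begin{enumerate}
\item There is $z^*\in[\delta,1-\delta]^C$ with $Vz^*=t$.
\item There are pairwise disjoint bases $B_0,\ldots,B_{k+1}\subseteq C$ such that, for each $i$, every column with index outside $B_0\cup\cdots\cup B_i$ is a linear combination of the columns of $V_{B_i}$ with coefficients in $[-1,1]$.
\item $V_{B_{k+1}}$ is the identity matrix.
\end{enumerate}
\end{definition}

In this section $(V,t)$ is normalized of order $k$. We write
\[ H=B_0\cup\cdots\cup B_{k+1},\qquad L=C\setminus H,\qquad F=M_H. \]
By Items~2 and~3, the columns $v_j=(v_{j,1},\ldots,v_{j,m})^\top$ with $j\in L$ have entries in $[-1,1]$. By \eqref{eq:convolution},
\begin{align}\label{eq:split}
 M_C(t)=\EE\,F(t-V_Lx),
\end{align}
where $x$ is uniform on $[0,1]^L$. A single value of $F$ can be found by Lemma~\ref{lem:exact}. The idea is to replace $V_Lx$ in \eqref{eq:split} by a random point of the lattice $h\ZZ^m$, so that few values of $F$ are needed.

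Let $h>0$. Given $x$, draw independent vectors $Z_j\in\ZZ^m$, $j\in L$, with
\[ \Pr(Z_j=z\mid x)=\prod_{l=1}^m\beta\Bigl(\frac{x_jv_{j,l}}h-z_l\Bigr). \]
Since the $x_j$ are independent, the $Z_j$ are also independent without conditioning, and their distributions are
\begin{align}\label{eq:pi}
 \pi_{j,h}(z)=\int_0^1\prod_{l=1}^m\beta\Bigl(\frac{uv_{j,l}}h-z_l\Bigr)\rd u.
\end{align}
Let $\pi_h$ be the convolution of the $\pi_{j,h}$, $j\in L$, and define
\begin{align}\label{eq:Q}
 Q(h):=\EE\,F\Bigl(t-h\sum_{j\in L}Z_j\Bigr)=\sum_{z\in\ZZ^m}\pi_h(z)F(t-hz).
\end{align}
This is a finite sum, and no sampling is needed to compute it. By itself $Q(h)$ is an approximation of low order. Its merit is that its error has an expansion in powers of $h$, whatever the position of the columns relative to the lattice. We state the resulting error bound first, and prove the expansion in Sections~\ref{subsec:derivatives} and~\ref{subsec:expansion}.

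\subsection{Relative error bound}
Put
\[ \Gamma:=3m^2ks^3. \]

\begin{theorem}\label{thm:error}
Let $(V,t)$ be normalized of order $k$. For $0<h\leq1/\Gamma$, we have
\[ \Bigl|\sum_{\nu=0}^{k-1}a_\nu Q(2^{-\nu}h)-M_C(t)\Bigr|\leq24\,(\Gamma h)^kM_C(t). \]
\end{theorem}

\begin{proof}
Insert the expansion of Theorem~\ref{thm:expansion} below. By Lemma~\ref{lem:weights}, the constant term is reproduced and the terms of orders $1,\ldots,k-1$ cancel. What is left is
\[ \Bigl|\sum_{\nu=0}^{k-1}a_\nu R(2^{-\nu}h)\Bigr|\leq8\,(\Gamma h)^kM_C(t)\sum_{\nu=0}^{k-1}|a_\nu|2^{-\nu k}\leq24\,(\Gamma h)^kM_C(t). \qedhere \]
\end{proof}

\subsection{Average size of the derivatives}\label{subsec:derivatives}
A uniform bound on the derivatives of $F$ would only give an additive error. To get a relative error, we bound their average by volumes of faces of a polytope whose volume is close to $M_C(t)$.

Let $J=C\setminus B_{k+1}$ and $d=|J|=s-m$. For $\rho\geq0$, put
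\[ K_\rho=\bigl\{z\in[0,1]^J\colon t-V_Jz\in[-\rho,1+\rho]^m\bigr\}. \]
Formula \eqref{eq:box} with the basis $B_{k+1}$ gives $\vol(K_0)=M_C(t)$. Let $\mathcal T$ be the family of the $m^k$ sets which consist of one index from each of $B_1,\ldots,B_k$.

\begin{lemma}\label{lem:faces}
Let $0\leq\rho\leq\delta/s$, $T\in\mathcal T$ and $\sigma\in\{0,1\}^T$. The face $G=\{z\in K_\rho\colon z_T=\sigma\}$ satisfies
\[ \vol_{d-k}(G)\leq e^2(ks^2)^kM_C(t). \]
\end{lemma}

\begin{proof}
Put $\theta=\rho/\delta\leq1/s$. We have $t-V_Jz_J^*=z^*_{B_{k+1}}\in[\delta,1-\delta]^m$, so the map $z\mapsto(z+\theta z^*_J)/(1+\theta)$ sends $K_\rho$ into $K_0$. Hence
\begin{align}\label{eq:enlarge}
 \vol(K_\rho)\leq(1+\theta)^d\vol(K_0)\leq e\,M_C(t).
\end{align}

Let $y\in[-\delta/k,\delta/k]^T$. By Item~2 of Definition~\ref{def:normal} with $i=0$, we can write $V_Ty=V_{B_0}c$ with $\|c\|_\infty\leq\delta$. Let $q(y)$ be obtained from $z^*_J$ by adding $y$ to the coordinates in $T$ and subtracting $c$ from the coordinates in $B_0$. Then $q(y)\in[0,1]^J$ and $V_Jq(y)=V_Jz_J^*$, so that $q(y)\in K_\rho$. By convexity,
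\[ \Bigl(1-\frac1d\Bigr)G+\frac1d\,q(y)\subseteq K_\rho. \]
The set on the left lies in the affine subspace
\[ z_T=\Bigl(1-\frac1d\Bigr)\sigma+\frac{z^*_T+y}d, \]
and its $(d-k)$-dimensional volume is $(1-1/d)^{d-k}\vol_{d-k}(G)\geq\vol_{d-k}(G)/e$. As $y$ varies, these values of $z_T$ fill a $k$-dimensional cube of side length $2\delta/(kd)\geq1/(ks^2)$. Fubini's theorem yields
\[ \vol(K_\rho)\geq\frac{\vol_{d-k}(G)}{e\,(ks^2)^k}. \]
Combining this with \eqref{eq:enlarge} proves the claim.
\end{proof}

\begin{lemma}\label{lem:average}
The function $F$ is $k$ times continuously differentiable. For $0\leq\rho\leq\delta/s$, we have
\[ \int_{[0,1]^L}\ \max_{|\alpha|=k}\ \max_{\|y\|_\infty\leq\rho}\bigl|D^\alpha F(t-V_Lx+y)\bigr|\rd x\leq e^2(2mks^2)^kM_C(t). \]
\end{lemma}

\begin{proof}
Consider $k$ successive partial derivatives of $F$. The standard unit vectors are the columns of $V_{B_{k+1}}$. So the direction of the $i$-th derivative is a combination of the columns of $V_{B_i}$ with coefficients in $[-1,1]$, and we apply Lemma~\ref{lem:derivative} with $B=B_i$. This is allowed, since before the $i$-th step only indices from $B_1,\ldots,B_{i-1}$ have been removed, while $B_0$, $B_i$ and $B_{k+1}$ are intact. We conclude that $F\in C^k(\RR^m)$ and that
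\begin{align}\label{eq:pointwise}
 \max_{|\alpha|=k}|D^\alpha F(u)|\leq\sum_{T\in\mathcal T}\sum_{\sigma\in\{0,1\}^T}M_{H\setminus T}(u-V_T\sigma)\qquad\text{for all $u\in\RR^m$.}
\end{align}

Fix $T$ and $\sigma$, and let $U=H\setminus(T\cup B_{k+1})$. By \eqref{eq:box} with the basis $B_{k+1}$, for all $\|y\|_\infty\leq\rho$ we have
\begin{align*}
 & M_{H\setminus T}(t-V_Lx-V_T\sigma+y)\\
 &\qquad\leq\vol\bigl\{z\in[0,1]^U\colon t-V_Lx-V_T\sigma-V_Uz\in[-\rho,1+\rho]^m\bigr\}.
\end{align*}
The right-hand side does not involve $y$. Since $J$ is the disjoint union of $L$, $T$ and $U$, its integral over $x\in[0,1]^L$ is the $(d-k)$-dimensional volume of the face in Lemma~\ref{lem:faces}. Summing over the $(2m)^k$ terms of \eqref{eq:pointwise} gives the result.
\end{proof}

\subsection{Expansion in the mesh size}\label{subsec:expansion}

\begin{theorem}\label{thm:expansion}
Let $(V,t)$ be normalized of order $k$. There are numbers $c_1,\ldots,c_{k-1}$, independent of $h$, such that for $0<h\leq1/\Gamma$ we have
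\[ Q(h)=M_C(t)+\sum_{\tau=1}^{k-1}c_\tau h^\tau+R(h),\qquad|R(h)|\leq8\,(\Gamma h)^kM_C(t). \]
\end{theorem}

\begin{proof}
Let
\[ Y=\sum_{j\in L}\Bigl(\frac{x_jv_j}h-Z_j\Bigr) \]
be the total rounding error, so that $Q(h)=\EE\,F(t-V_Lx+hY)$. Each coordinate of each summand is at most $k/2$ in absolute value. Hence $\|hY\|_\infty\leq\rho$, where $\rho:=hks/2$. The assumption on $h$ ensures that $\rho\leq1/(2s^2)=\delta/s$.

Given $x$, the $m|L|$ coordinates of the summands of $Y$ are independent. By Lemma~\ref{lem:moments}, their moments of order less than $k$ are those of $\beta$. It follows that
\[ \mu_\alpha:=\EE[Y^\alpha\mid x],\qquad|\alpha|<k, \]
depends neither on $x$ nor on $h$.

Now expand $F$ around $t-V_Lx$ by Taylor's theorem, and take expectations, first given $x$ and then over $x$. By \eqref{eq:split}, the term of order $0$ is $M_C(t)$. The term of order $\tau<k$ is $c_\tau h^\tau$, with
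\[ c_\tau=\sum_{|\alpha|=\tau}\frac{\mu_\alpha}{\alpha!}\int_{[0,1]^L}D^\alpha F(t-V_Lx)\rd x. \]
As $\|hY\|_1\leq m\rho$, the Taylor remainder is bounded in absolute value by
\[ \frac{(m\rho)^k}{k!}\max_{|\alpha|=k}\ \max_{\|y\|_\infty\leq\rho}\bigl|D^\alpha F(t-V_Lx+y)\bigr|. \]
Using Lemma~\ref{lem:average} and $k!\geq(k/e)^k$, we obtain
\[ |R(h)|\leq e^2\,\frac{(m^2k^2s^3h)^k}{k!}\,M_C(t)\leq e^2\,(e\,m^2ks^3h)^kM_C(t)\leq8\,(\Gamma h)^kM_C(t). \qedhere \]
\end{proof}

\section{The volume algorithm}\label{sec:algorithm}

\subsection{Accuracy analysis}
A zero row of $A$ is either redundant or makes $P$ empty. If no rows are left after deleting the redundant ones, the volume is $1$. Whether $P$ has an interior point is decided by linear programming, and if it has none, the volume is $0$. So we assume from now on that $m\geq1$, that $A$ has no zero row, and that $P$ has an interior point.

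\begin{algorithm}\label{alg:volume}
Given $A$, $b$ and $\lambda$, put $\eps=2^{-\lambda}$ and $k=\max(2,\lceil\sqrt\lambda\,\rceil)$.
\begin{enumerate}
\item For $1\leq j\leq n+m$, find the range $[p_j,p_j+r_j]$ of the $j$-th coordinate of $(x,\,b-Ax)$ over $x\in P$. Set
\[ V^0=(A\mid I)\diag(r_1,\ldots,r_{n+m}),\qquad t^0=b-(A\mid I)\,p. \]
\item Let $w_1,\ldots,w_m$ be the last $m$ columns of $V^0$, and let
\[ \eta=\frac{\eps}{8n(n+m)(k+2)}. \]
Form $V^1$ by appending to $V^0$ exactly $k+2$ copies of each of $\eta w_1,\ldots,\eta w_m$, and set
\[ t^1=t^0+\frac{\eta(k+2)}2\,(w_1+\cdots+w_m). \]
\item For $i=0,\ldots,k+1$, choose a set $B_i$ of $m$ column indices of $V^1$ outside $B_0\cup\cdots\cup B_{i-1}$ which maximizes $|\det V^1_{B_i}|$. Set
\[ W=V^1_{B_{k+1}},\qquad V=W^{-1}V^1,\qquad t=W^{-1}t^1. \]
\item With $h=2^{-k-3}/\Gamma$, compute $Q(2^{-\nu}h)$ for $0\leq\nu<k$ from \eqref{eq:pi} and \eqref{eq:Q}, and return
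\[ \widetilde v=\frac{r_1\cdots r_{n+m}}{|\det W|}\sum_{\nu=0}^{k-1}a_\nu Q(2^{-\nu}h). \]
\end{enumerate}
\end{algorithm}

\noindent
Step~1 produces a point of the fibre far from the boundary of the cube. Step~2 only serves to guarantee that enough disjoint bases exist.

\begin{theorem}\label{thm:accuracy}
The output of Algorithm~\ref{alg:volume} satisfies $|\widetilde v-\vol(P)|\leq\eps\vol(P)$.
\end{theorem}

\begin{proof}
Write $M^0$ and $M^1$ for the box splines formed with all columns of $V^0$ and of $V^1$, respectively.

We begin with Step~1. Our assumptions imply $r_j>0$ for all $j$. The substitution
\[ (x,\,b-Ax)=p+\diag(r_1,\ldots,r_{n+m})\,z \]
maps $P$ into the fibre $\{z\in[0,1]^{n+m}\colon V^0z=t^0\}$. It maps onto this fibre, because $[p_j,p_j+r_j]\subseteq[0,1]$ for $j\leq n$ and $p_j\geq0$ for $j>n$. Applying \eqref{eq:box} with the last $m$ columns as the basis, we find
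\begin{align}\label{eq:step1}
 \vol(P)=r_1\cdots r_{n+m}\,M^0(t^0).
\end{align}
For each $j$, the fibre contains a point with $z_j=0$ and a point with $z_j=1$. The average $z^0$ of these $2(n+m)$ points belongs to the fibre and to $[\delta_0,1-\delta_0]^{n+m}$, where $\delta_0=1/(2(n+m))$.

Next consider Step~2. By \eqref{eq:convolution}, $M^1(t^1)$ is an average of values $M^0(t^0+V^0c)$ with
\[ \|c\|_\infty\leq\frac{\eta(k+2)}2=\theta\delta_0,\qquad\theta=\frac{\eps}{8n}. \]
Lemma~\ref{lem:perturb} with $d=n$ gives
\begin{align}\label{eq:step2}
 |M^1(t^1)-M^0(t^0)|\leq\frac\eps4\,M^0(t^0).
\end{align}
Let $z^*$ be the vector $z^0$ extended by the value $1/2$ in all new coordinates. Then $V^1z^*=t^1$. As $V^1$ has $s=n+m+(k+2)m$ columns, we have $\delta=1/(2s)\leq\delta_0$, and thus $z^*\in[\delta,1-\delta]^s$.

In Step~3, a basis contains at most one copy of each $\eta w_l$. After at most $k+1$ bases have been removed, a copy of each $\eta w_l$ is still available, so every $B_i$ is a basis. By Cramer's rule and the maximality of $|\det V^1_{B_i}|$, each column outside $B_0\cup\cdots\cup B_i$ is a combination of the columns of $V^1_{B_i}$ with coefficients in $[-1,1]$. Multiplication by $W^{-1}$ preserves this property and the equation satisfied by $z^*$. Therefore $(V,t)$ is normalized of order $k$, and \eqref{eq:box} shows that
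\begin{align}\label{eq:step3}
 M_C(t)=|\det W|\,M^1(t^1).
\end{align}

Finally, by Theorem~\ref{thm:error}, the extrapolated value in Step~4 approximates $M_C(t)$ with relative error at most
\[ 24\cdot2^{-k(k+3)}\leq\tfrac12\,2^{-k^2}\leq\frac\eps2. \]
Together with \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, this bounds the relative error of $\widetilde v$ by $(1+\eps/2)(1+\eps/4)-1\leq\eps$.
\end{proof}

\subsection{Computational cost}

\begin{theorem}\label{thm:cost}
Algorithm~\ref{alg:volume} can be carried out in exact rational arithmetic with $(\ell\,2^{\sqrt\lambda})^{O(m)}$ bit operations, where the implied constant is absolute.
\end{theorem}

\begin{proof}
Put $S=\ell\,2^k$. The numbers $\lambda$, $s$, $\Gamma$ and $2^\nu/h$ for $\nu<k$ are all at most $S^{O(1)}$. Steps~1 and~2 cost $S^{O(1)}$. Step~3 evaluates at most $(k+2)s^m$ determinants. The entries of $V$ and $t$, and the weights $a_\nu$, have length $S^{O(1)}$.

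Consider one mesh size $h'=2^{-\nu}h$ in Step~4. For $j\in L$ we have $\|v_j\|_\infty\leq1$, so $\pi_{j,h'}$ is supported on $\|z\|_\infty\leq1/h'+k/2$. All partial convolutions of these distributions are therefore supported in a fixed cube containing $S^{O(m)}$ integer points.

By \eqref{eq:bspline}, the integrand in \eqref{eq:pi} is a piecewise polynomial in $u$ with at most $m(k+1)$ rational breakpoints and degree at most $m(k-1)$. Each value $\pi_{j,h'}(z)$ is thus computed at cost $S^{O(1)}$. All these values have a common denominator of length $S^{O(m)}$. Working over this denominator, we obtain $\pi_{h'}$ by fewer than $s$ convolutions of integer arrays, at total cost $S^{O(m)}$.

By \eqref{eq:box} with the basis $B_{k+1}$, each value $F(t-h'z)$ is the volume of a polytope given by $2(k+2)m$ inequalities of total length $S^{O(1)}$. Lemma~\ref{lem:exact} computes it at cost $2^{O(mk)}S^{O(1)}=S^{O(m)}$. Hence \eqref{eq:Q} is a sum of $S^{O(m)}$ rational numbers, each of length $S^{O(m)}$, and is evaluated at cost $S^{O(m)}$. There are $k$ mesh sizes, and $k\leq\sqrt\lambda+1$, which finishes the proof.
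\end{proof}

Theorems~\ref{thm:accuracy} and~\ref{thm:cost} establish the bound \eqref{eq:cost}.

\begin{remark}
The same bound applies to integrals of piecewise linear functions of the form $g=(\min_{1\leq l\leq m}g_l)_+$, where the $g_l$ are affine with rational coefficients. Indeed, for any rational upper bound $\gamma>0$ of $g$ on the cube,
\[ \int_{[0,1]^n}g(x)\rd x=\gamma\vol\bigl\{(x,y)\in[0,1]^{n+1}\colon\gamma y\leq g_l(x)\text{ for all $l$}\bigr\}. \]
\end{remark}

\section{Optimality of the dependence on the accuracy}\label{sec:lower}
ETH \cite{IP01} asserts that there is $c>0$ such that no deterministic algorithm decides 3-SAT with $n'$ variables in time $O(2^{cn'})$. By the sparsification lemma \cite{IPZ01}, it implies the same statement, with another constant, when $n'$ is the number of variables plus the number of clauses. The textbook reduction \cite[Section~34.5.5]{CLRS} turns such a formula into an instance of Subset Sum with $N=2n'$ numbers, in which the numbers and the target have at most $n'$ decimal digits. This gives the following known consequence.

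\begin{lemma}\label{lem:eth}
Assume ETH. There is $\kappa>0$ such that no deterministic algorithm with cost $O(2^{\kappa N})$ decides, for given positive integers $g_1,\ldots,g_N,\tau<4^N$, whether some subset of the $g_j$ has sum $\tau$.
\end{lemma}

We now check that $O(N^2)$ digits of a few volumes suffice to solve such an instance.

\begin{lemma}\label{lem:reduction}
For $N\geq2$, an instance as in Lemma~\ref{lem:eth} can be decided in polynomial time from approximations, each with additive error at most $2^{-6N^2}$, to the volumes of $O(N^2)$ knapsack polytopes in dimension $N$. These polytopes have positive integer data and are computable in polynomial time.
\end{lemma}

\begin{proof}
Put $G=N4^N$ and $\alpha_j=g_j+G$, so that $\alpha_j\leq2^{3N}$. For $U\subseteq\{1,\ldots,N\}$, write $\alpha(U)=\sum_{j\in U}\alpha_j$. Fix $r\in\{1,\ldots,N\}$ and let $T=\tau+rG$. Both $\tau$ and all subset sums of the $g_j$ are less than $G$. Thus $\alpha(U)=T$ holds if and only if $U$ is a solution with $|U|=r$. Denote the number of such solutions by $N_r$.

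By inclusion and exclusion,
\begin{align*}
 \Phi(u)&:=\vol\Bigl\{x\in[0,1]^N\colon\sum_{j=1}^N\alpha_jx_j\leq u\Bigr\}\\
 &\phantom{:}=\frac1{N!\,\alpha_1\cdots\alpha_N}\sum_{U}(-1)^{|U|}\bigl(u-\alpha(U)\bigr)_+^N.
\end{align*}
On each of the intervals $[T-1,T]$ and $[T,T+1]$, the function $\Phi$ is a polynomial of degree at most $N$. The coefficients of $u^N$ in these two polynomials differ by $(-1)^rN_r/(N!\,\alpha_1\cdots\alpha_N)$. Taking $N$-th differences with step $1/N$ on both intervals, we get
\[ \sum_{i=0}^N(-1)^{N-i}\binom Ni\Bigl(\Phi\Bigl(T+\frac iN\Bigr)-\Phi\Bigl(T-1+\frac iN\Bigr)\Bigr)=\frac{(-1)^rN_r}{N^N\alpha_1\cdots\alpha_N}. \]
The denominator on the right is at most $2^{4N^2}$. Replacing the values of $\Phi$ by their approximations changes the left-hand side by at most
\[ 2^{N+1}\,2^{-6N^2}<\tfrac12\,2^{-4N^2}. \]
So the integer $N_r$ is found by rounding, and we repeat this for every $r$. Multiplying each constraint by $N$ makes its data integral.
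\end{proof}

\begin{theorem}\label{thm:lower}
Assume ETH. There is $c>0$ such that no deterministic algorithm with cost $\ell^{O(1)}2^{c\sqrt\lambda}$ approximates the volume of every knapsack polytope with positive integer data to within additive error $2^{-\lambda}$.
\end{theorem}

\begin{proof}
Take $c=\kappa/3$. By Lemma~\ref{lem:reduction} with $\lambda=6N^2$, such an algorithm would decide the instances of Lemma~\ref{lem:eth} at cost $N^{O(1)}2^{\sqrt6\,\kappa N/3}=O(2^{\kappa N})$.
\end{proof}

Since $\vol(P)\leq1$, the theorem also applies to relative error. It extends to every fixed $m$ by repeating the constraint. In terms of the number of digits, the upper and lower bounds take the following form.

\begin{corollary}\label{cor:digits}
Let $m\geq1$ be fixed.
\begin{enumerate}
\item For every constant $c>0$, the volume of $P(A,b)$ can be computed with relative error $2^{-c(\log\ell)^2}$ in deterministic polynomial time.
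\item Assume ETH, and let $\lambda(\ell)/(\log\ell)^2\to\infty$. Then no deterministic polynomial-time algorithm computes the volume of $P(A,b)$ with additive error $2^{-\lambda(\ell)}$ for all inputs.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item follows from Theorems~\ref{thm:accuracy} and~\ref{thm:cost}. For the second, suppose there is such an algorithm with cost $O(\ell^q)$. Add variables with zero coefficients to each polytope of Lemma~\ref{lem:reduction} until its encoding length first exceeds $2^{\kappa N/(2q)}$. This does not change the volume. For large $N$ we then have $\lambda(\ell)\geq6N^2$, and the instance of Subset Sum is decided at cost $N^{O(1)}2^{\kappa N/2}$. This contradicts Lemma~\ref{lem:eth}.
\end{proof}

\begin{remark}
There is no analogue of Theorem~\ref{thm:cost} for counting the points of $\{0,1\}^N$ in a halfspace. Relative error $2^{-N-2}$ already determines the count exactly, and the counts for the capacities $\tau$ and $\tau-1$ decide Subset Sum. By Lemma~\ref{lem:eth}, a cost of $\ell^{O(1)}\eps^{-\kappa/2}$ is therefore impossible under ETH.
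\end{remark}

\begin{remark}
Our bounds match for each fixed $m$, up to the constant in the exponent. We do not know the best constant, nor whether the exponent in \eqref{eq:cost} has to grow linearly in $m$. The constants in Algorithm~\ref{alg:volume} were chosen to keep the proofs short, and we have not tested its practical performance.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AK16} {\sc E. Ando and S. Kijima}, \emph{An FPTAS for the volume computation of 0-1 knapsack polytopes based on approximate convolution}, Algorithmica 76 (2016), pp.~1245--1263.
\bibitem{AwK08} {\sc B. Awerbuch and R. Kleinberg}, \emph{Online linear optimization and adaptive routing}, J. Comput. System Sci. 74 (2008), pp.~97--114.
\bibitem{BHRbook} {\sc C. de Boor, K. H\"ollig and S. Riemenschneider}, \emph{Box Splines}, Springer, New York, 1993.
\bibitem{B26} {\sc C. Buchheim}, \emph{On the complexity of two-stage stochastic linear optimization with small second stage}, arXiv:2605.25028, 2026.
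\bibitem{BEF00} {\sc B. B\"ueler, A. Enge and K. Fukuda}, \emph{Exact volume computation for polytopes: a practical study}, in: Polytopes -- Combinatorics and Computation, Birkh\"auser, Basel, 2000, pp.~131--154.
\bibitem{CMMZ26} {\sc L. Chen, B. Ma, Y. Mao and G. Zhang}, \emph{Approximately counting knapsack solutions in almost linear time}, arXiv:2611.41067, 2026.
\bibitem{CLRS} {\sc T.~H. Cormen, C.~E. Leiserson, R.~L. Rivest and C. Stein}, \emph{Introduction to Algorithms}, 3rd ed., MIT Press, Cambridge, MA, 2009.
\bibitem{DGY19} {\sc J. Dick, T. Goda and T. Yoshiki}, \emph{Richardson extrapolation of polynomial lattice rules}, SIAM J. Numer. Anal. 57 (2019), pp.~44--69.
\bibitem{DF88} {\sc M.~E. Dyer and A.~M. Frieze}, \emph{On the complexity of computing the volume of a polyhedron}, SIAM J. Comput. 17 (1988), pp.~967--974.
\bibitem{DFK91} {\sc M. Dyer, A. Frieze and R. Kannan}, \emph{A random polynomial-time algorithm for approximating the volume of convex bodies}, J. ACM 38 (1991), pp.~1--17.
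\bibitem{GKMSVV11} {\sc P. Gopalan, A. Klivans, R. Meka, D. \v{S}tefankovi\v{c}, S. Vempala and E. Vigoda}, \emph{An FPTAS for \#Knapsack and related counting problems}, in: Proc. 52nd IEEE Symposium on Foundations of Computer Science, 2011, pp.~817--826.
\bibitem{GS93} {\sc R.~M. Gray and T.~G. Stockham}, \emph{Dithered quantizers}, IEEE Trans. Inform. Theory 39 (1993), pp.~805--812.
\bibitem{G26} {\sc K. Gunluk}, \emph{Deterministic volume estimation of truncated hypercubes}, arXiv:2605.19809, 2026.
\bibitem{IP01} {\sc R. Impagliazzo and R. Paturi}, \emph{On the complexity of $k$-SAT}, J. Comput. System Sci. 62 (2001), pp.~367--375.
\bibitem{IPZ01} {\sc R. Impagliazzo, R. Paturi and F. Zane}, \emph{Which problems have strongly exponential complexity?}, J. Comput. System Sci. 63 (2001), pp.~512--530.
\bibitem{JPS26} {\sc C. Jin, J. Park and B. Saha}, \emph{Faster deterministic approximation for counting knapsack}, arXiv:2610.14595, 2026.
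\bibitem{L83} {\sc J.~B. Lasserre}, \emph{An analytical expression and an algorithm for the volume of a convex polyhedron in $\RR^n$}, J. Optim. Theory Appl. 39 (1983), pp.~363--377.
\bibitem{LS14} {\sc J. Li and T. Shi}, \emph{A fully polynomial-time approximation scheme for approximating a sum of random variables}, Oper. Res. Lett. 42 (2014), pp.~197--202.
\bibitem{S46} {\sc I.~J. Schoenberg}, \emph{Contributions to the problem of approximation of equidistant data by analytic functions, Part A}, Quart. Appl. Math. 4 (1946), pp.~45--99.
\bibitem{Sbook} {\sc A. Schrijver}, \emph{Theory of Linear and Integer Programming}, Wiley, Chichester, 1986.
\bibitem{S07} {\sc R.~A. Servedio}, \emph{Every linear threshold function has a low-weight approximator}, Comput. Complexity 16 (2007), pp.~180--209.
\end{thebibliography}

\end{document}
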